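# Bondal–Orlov reconstruction for ℚ-Gorenstein varieties holds in dimension three and fails in dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a normal complex projective variety whose canonical divisor is ℚ-Cartier and ample or anti-ample. We prove that $D^b(X)$ determines $X$ among normal projective varieties when $\dim X\le 3$, with no further condition on the singularities. The same holds in every dimension if $K_X$ is Cartier, if the non-Gorenstein points are isolated, or if the Picard number is one. In general the statement is false: we construct a flip of Cohen–Macaulay fourfolds whose two sides are derived equivalent, and one of which has ample canonical divisor.

## 1. Introduction

Varieties are integral and defined over ℂ. We write $D^b(X)$ for the bounded derived category of coherent sheaves. Equivalences are exact and ℂ-linear. A normal variety is *ℚ-Gorenstein* if its canonical divisor is ℚ-Cartier; it need not be Cohen–Macaulay.

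### The problem and previous results

Bondal and Orlov [BO] proved that a smooth projective variety with ample or anti-ample canonical bundle is determined by its derived category. Canonical models and singular Fano varieties are usually only ℚ-Gorenstein, so it is natural to ask whether the theorem holds for ℚ-Gorenstein varieties. The following was known.

* Ballard [Ba2] proved the theorem for Gorenstein projective varieties. The most general version for schemes that I know is due to Ito and Olander [IO, Theorem 1.2]. It weakens ampleness and properness, but assumes that both schemes are Gorenstein.
* Without the Gorenstein hypothesis, Spence [Sp] proved reconstruction for integral projective curves.
* Kawamata [Ka2] and Ito–Olander [IO] proved versions for smooth orbifolds. These use the derived category of the stack, not that of the singular variety.
* Hernández Ruipérez, López Martín and Sancho de Salas [HLS, Theorem 4.4] showed, under equidimensionality hypotheses, that the Cohen–Macaulay and Gorenstein properties pass to Fourier–Mukai partners. These hypotheses were removed in [GL] and [La]. Lank [La] also proved that dimension and depths are preserved.

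### Results

**Theorem A.** *Let $X$ and $Y$ be normal projective varieties with $D^b(X)\simeq D^b(Y)$.*

1. *The graded rings $\bigoplus_{m\in\mathbb Z}H^0(X,mK_X)$ and $\bigoplus_{m\in\mathbb Z}H^0(Y,mK_Y)$ are isomorphic.*

*Assume further that $K_X$ is ℚ-Cartier and that $\epsilon K_X$ is ample, where $\epsilon=\pm1$.*

2. *There is an isomorphism between the Gorenstein loci of $X$ and $Y$ such that the induced isomorphism of class groups identifies $\operatorname{Pic}X$ with $\operatorname{Pic}Y$. In particular, $K_Y$ is ℚ-Cartier of the same index as $K_X$.*
3. *We have $X\cong Y$ in each of the following cases:*
   * *(a) $\dim X\le3$;*
   * *(b) $K_X$ is Cartier;*
   * *(c) $X$ has only finitely many non-Gorenstein points;*
   * *(d) $X$ has Picard number one;*
   * *(e) $\epsilon K_Y$ is nef.*

Case (a) covers all canonical models and all singular Fano varieties of dimension at most three. Case (b) removes the Cohen–Macaulay hypothesis from Ballard's theorem for normal varieties. By (e), two derived equivalent canonical models, or two derived equivalent singular Fano varieties, are isomorphic in any dimension. For smooth varieties, part (1) is due to Orlov; see [Hu, Proposition 6.1].

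**Theorem B.**

1. *For every $n\ge4$ there are normal, Cohen–Macaulay, ℚ-Gorenstein projective $n$-folds $X$ and $Y$ with $D^b(X)\simeq D^b(Y)$, such that $K_X$ is ample and $K_Y$ is not nef. They are related by a flip: there are small birational morphisms $Y\to S\leftarrow X$ for which $-K_Y$ and $K_X$ are relatively ample.*
2. *For every $n\ge6$ there are two derived equivalent normal, Cohen–Macaulay, ℚ-Gorenstein projective $n$-folds such that $-K$ is ample on one and not nef on the other.*

Thus reconstruction holds for all canonically polarised normal $n$-folds if and only if $n\le3$.

Theorem B also shows that Kawamata's theorem that derived equivalent smooth varieties of general type are K-equivalent [Ka1] does not extend to ℚ-Gorenstein varieties, because K-equivalence preserves nefness of $K$.

Two questions are not settled here. One is the anti-ample case in dimensions 4 and 5. The other is whether a counterexample can be log terminal; the construction gives no control of discrepancies.

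### Method

The starting point is the key idea of [HLS]. A singular variety has no Serre functor on $D^b$, but the kernel of an equivalence has finite homological dimension over both factors. Relative duality for the kernel then replaces the Serre functor, and can be tested on zero-cycles.

For Theorem A we test the resulting identity on points and also on curves. For Theorem B we pull a standard flop back along a finite morphism of finite homological dimension. This preserves the derived equivalence. Using complexes supported at a point, we construct such a morphism that makes the canonical divisor relatively ample on one side.

## 2. The kernel of an equivalence

In Sections 2 and 3, $X$ and $Y$ are normal projective varieties and $\Phi:D^b(X)\to D^b(Y)$ is an equivalence with inverse $\Psi$. Let $p,q$ be the projections from $X\times Y$. Tensor products and restrictions of complexes are derived.

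Both functors preserve perfect complexes, since these are the objects $P$ such that, for every $F$, $\operatorname{Hom}(P,F[i])=0$ for $i\gg0$.

An object $\mathcal G\in D^b(X\times Y)$ has *finite homological dimension over $X$* if $\mathcal G\otimes p^*F$ is bounded for all $F\in D^b(X)$. We use the following facts.

* **(F1)** $\Phi$ is an integral functor with a kernel $\mathcal K\in D^b(X\times Y)$ ([Ba1, Corollary 1.3]; see also [LO]).
* **(F2)** $\Psi$ is the integral functor with kernel $\mathcal K'=R\mathcal Hom(\mathcal K,q^!\mathcal O_Y)$. Both kernels have finite homological dimension over both factors [HLS, Proposition 2.10].
* **(F3)** We have $\mathcal K\cong R\mathcal Hom(\mathcal K',q^!\mathcal O_Y)\cong R\mathcal Hom(\mathcal K',p^!\mathcal O_X)$, and likewise with $\mathcal K$ and $\mathcal K'$ exchanged [HLS, Propositions 2.11 and 4.2].
* **(F4)** If $\mathcal G$ has finite homological dimension over $X$ and $F\in D^b(X)$, then $R\mathcal Hom(\mathcal G,p^!\mathcal O_X)\otimes p^*F\cong R\mathcal Hom(\mathcal G,p^!F)$. The same holds for $Y$ [HLS, Proposition 2.8].

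Let $\omega^\bullet$ denote the dualizing complex. By (F3) and (F4),

$$\mathcal K\otimes p^*\omega_X^\bullet\;\cong\;R\mathcal Hom(\mathcal K',\omega^\bullet_{X\times Y})\;\cong\;\mathcal K\otimes q^*\omega_Y^\bullet, \tag{2.1}$$

and the same holds with $\mathcal K$ and $\mathcal K'$ exchanged.

By (F3), the two kernels have the same support $W$. It surjects onto both factors, because $\Phi(\mathcal O_x)=\mathcal K|_{x\times Y}$ and $\Psi(\mathcal O_y)=\mathcal K'|_{X\times y}$ are nonzero.

Let $U\subset X$ and $V\subset Y$ be the Gorenstein loci. Their complements have codimension at least two. The next lemma is a pointwise form of the invariance results in [HLS, GL, La].

**Lemma 2.1.** *We have $\dim X=\dim Y$ and $W\cap(U\times Y)=W\cap(X\times V)$.*

*Proof.* For a bounded above coherent complex $F$ and a closed point $z$, put
$$P(F,z)=\sum_i\dim H^{-i}(F|_z)\,t^i\in\mathbb Z((t)).$$
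This series is multiplicative in $F$. By Nakayama's lemma it is nonzero if $z\in\operatorname{Supp}F$.

For a closed point $(x,y)\in W$ we may therefore cancel $P(\mathcal K,(x,y))$ in (2.1). This gives $P(\omega_X^\bullet,x)=P(\omega_Y^\bullet,y)$. A closed point is Gorenstein exactly when this series has the form $t^n$, and then $n$ is the dimension of the variety. ∎

### Proof of Theorem A(1)

Consider the bigraded ring
$$\mathcal R^{a,b}=\operatorname{Hom}_{U\times V}\bigl(\mathcal K,\mathcal K\otimes(\omega_U^a\boxtimes\omega_V^b)\bigr),\qquad a,b\in\mathbb Z .$$

The integral functor $\mathrm{id}\times\Phi:D_{qc}(U\times X)\to D_{qc}(U\times Y)$ preserves direct sums. It sends the compact generators $P\boxtimes Q$, with $P,Q$ perfect, to the compact objects $P\boxtimes\Phi(Q)$. By the Künneth formula it is fully faithful on these generators, so it is fully faithful.

It sends the sheaf $\omega_U^m$ on the diagonal to $\mathcal K|_{U\times Y}\otimes p^*\omega_U^m$, which is supported in $U\times V$ by Lemma 2.1. Hence multiplication by sections gives a bijection $H^0(U,\omega_U^m)\to\mathcal R^{m,0}$.

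By (F3) and Grothendieck duality, the integral functor from $Y$ to $X$ with kernel $\mathcal K$ is $Q\mapsto\Psi(Q^\vee)^\vee$ on perfect complexes. It is thus an equivalence on perfect complexes, and the same argument gives $H^0(V,\omega_V^m)\cong\mathcal R^{0,m}$.

The isomorphism (2.1) is a unit $\theta\in\mathcal R^{-1,1}$. Multiplication by a section is central in $\mathcal R$. So the maps $\mathcal R^{m,0}\to\mathcal R^{0,m}$, $s\mapsto s\theta^m$, form an isomorphism of graded rings. Finally, $H^0(U,\omega_U^m)=H^0(X,mK_X)$ by normality, and likewise for $Y$. ∎

### Proof of Theorem A(2)

Choose $r>0$ such that $L_X=\epsilon rK_X$ is Cartier and very ample.

Let $y\in V$ be a closed point and put $F=\Psi(\mathcal O_y)$. By Lemma 2.1, $F$ is supported in $U$. By (2.1), $F\otimes\omega_U\cong F$, and so $F(L_X)\cong F$. The cohomology sheaves of $F$ therefore have constant Hilbert polynomial, hence finite support.

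Also $\operatorname{End}F=\mathbb C$ and $\operatorname{Hom}(F,F[i])=0$ for $i<0$. It follows that $F\cong\mathcal O_x[i]$ for some $x\in U$ and some $i$, by [Hu, Lemma 4.5], whose proof does not use smoothness. Then $\Phi(\mathcal O_x)\cong\mathcal O_y[-i]$. Every closed point of $U$ arises in this way, by Lemma 2.1 and the surjectivity of $W\to X$.

So $\mathcal K'|_{X\times V}$ has support finite over $V$, and its direct image on $V$ has one-dimensional derived fibres. That direct image is therefore a shifted line bundle. Hence $\mathcal K'|_{X\times V}$ is a shifted line bundle on the graph of a morphism $V\to U$.

In the same way, $\mathcal K|_{U\times Y}$ is a shifted line bundle on the graph of a morphism $U\to V$. Both graphs are reduced and have underlying set $W\cap(U\times V)$. So the two morphisms are mutually inverse, and we identify $U=V$.

We now have $\Psi(G)|_U\cong G|_U\otimes\mathcal N[i]$ for all $G\in D^b(Y)$, with a fixed line bundle $\mathcal N$ and a fixed $i$. Shift so that $i=0$. Then $\det\Psi(\mathcal O_Y)$ is a line bundle on $X$ extending $\mathcal N$. Twisting $\Psi$ by its inverse does not change $W$, so we may assume

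$$\Psi(G)|_U\cong G|_U,\qquad \Phi(F)|_U\cong F|_U \tag{2.2}$$

for all $G\in D^b(Y)$ and $F\in D^b(X)$.

If $G$ is a line bundle on $Y$, then $\det\Psi(G)$ is a line bundle on $X$ extending $G|_U$. The symmetric statement holds for $\Phi$. So $\operatorname{Pic}X=\operatorname{Pic}Y$ inside $\operatorname{Cl}X=\operatorname{Cl}U=\operatorname{Cl}Y$. ∎

## 3. Proof of Theorem A(3)

Keep the notation and the normalisation (2.2). Choose $K_X$ and $K_Y$ to agree on $U$, and put $L_Y=\epsilon rK_Y$. This divisor is Cartier.

Let $\Gamma$ be the normalisation of the closure of the diagonal copy of $U$ in $X\times Y$, with projections $u:\Gamma\to X$ and $v:\Gamma\to Y$. The map $(u,v)$ is finite with image in $W$, and $u^{-1}(U)=v^{-1}(U)\cong U$. The Cartier divisor
$$E=v^*L_Y-u^*L_X$$
is exceptional for both $u$ and $v$. If $v$ contracts a curve $C$, then $u$ does not, so

$$E\cdot C=-u^*L_X\cdot C<0. \tag{3.1}$$

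The negativity lemma [KM, Lemma 3.39] says that an exceptional Cartier divisor whose negative is relatively nef is effective. Hence $E\ge0$.

**Lemma 3.1.** *We have $X\cong Y$ if either*

* *(i) $v$ contracts no curve, or*
* *(ii) $v^*L_Y\cdot C\ge0$ for every curve $C$ contracted by $u$.*

*Proof.* In case (ii), $E$ is $u$-nef, so $E\le0$ by the negativity lemma. Thus $E=0$, and (3.1) gives (i).

In case (i), $v$ is an isomorphism by Zariski's main theorem. We obtain a morphism $Y\to X$ that is the identity on $U$. By Theorem A(2), an ample line bundle on $Y$ is pulled back from $X$. So the morphism is finite and birational, hence an isomorphism. ∎

### Cases (c), (d) and (e)

A curve contracted by $v$ maps onto a curve in $X\setminus U$. So (c) follows from Lemma 3.1(i). This includes the case $\dim X\le2$.

Case (e) follows from Lemma 3.1(ii).

In case (d), an ample line bundle on $Y$ corresponds to a line bundle on $X$ with the same section ring. The latter is big, and hence ample because the Picard number is one. Taking Proj gives $X\cong Y$.

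### Case (a)

Let $\dim X=3$. We first show that $L_X^3=L_Y^3$.

For $j\in\mathbb Z$, put $F_j=\Psi(\mathcal O_Y(jL_Y))$. By (2.2), this perfect complex has rank one and determinant $\mathcal O_X(jL_X)$. As operators on rational Chow groups we can therefore write
$$\operatorname{ch}(F_j)=e^{jL_X}(1+\beta_j+\gamma_j),\qquad \operatorname{ch}(F_j^\vee)=e^{-jL_X}(1+\beta_j-\gamma_j),$$
with $\beta_j$ of degree two and $\gamma_j$ of degree three.

Riemann–Roch for singular varieties [Fu, §18.3] gives $\chi(X,F)=\deg(\operatorname{ch}(F)\cap\operatorname{Td}X)$ for perfect $F$. Restricting to the smooth locus shows that
$$\operatorname{Td}X=[X]-\tfrac12K_X+(\text{terms of dimension}\le1).$$

Write $K_X=\kappa L_X$, where $\kappa=\epsilon/r\ne0$. Set
$$b_j=\deg(L_X\beta_j\cap[X]),\qquad c_j=\deg(\gamma_j\cap[X]),\qquad \Pi(j)=\chi(Y,jL_Y)-\chi(X,jL_X).$$
Since $\Psi$ is an equivalence, $\chi(Y,(j-i)L_Y)=\chi(X,F_i^\vee\otimes F_j)$. Therefore

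$$\Pi(j-i)=\Bigl(j-i-\frac\kappa2\Bigr)(b_i+b_j)+c_j-c_i \qquad(i,j\in\mathbb Z). \tag{3.2}$$

Taking $i=j$ gives $\Pi(0)=-\kappa b_j$, so $b_j$ is independent of $j$. Taking $j=i+1$ then shows that $c_{i+1}-c_i$ is constant. Taking $i=0$ shows that the polynomial $\Pi$ has degree at most one. Its cubic coefficient is $(L_Y^3-L_X^3)/6$, so $L_X^3=L_Y^3$.

Put $A=u^*L_X$ and $A'=v^*L_Y=A+E$. Since $E$ is exceptional for both maps, $EA^2=EA'^2=0$. Hence

$$0=A'^3-A^3=E(A'^2+A'A+A^2)=E^2A. \tag{3.3}$$

Suppose that $v$ contracts a curve $C$. By (3.1), $C\subset\operatorname{Supp}E$ and $A\cdot C>0$. The pullback $G$ of a general member of $|L_X|$ is an integral surface by Bertini's theorem, and it meets $C$. So $E|_G$ is a nonzero effective Cartier divisor.

We have $(A|_G)^2>0$ and $A|_G\cdot E|_G=0$. The Hodge index theorem, applied on a resolution of $G$, gives $E^2A=(E|_G)^2<0$. This contradicts (3.3). So Lemma 3.1(i) applies.

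### Case (b)

The next lemma is a form of Hochster's canonical element theorem [Ho].

**Lemma 3.2.** *Let $Z$ be a normal $n$-dimensional variety with $K_Z$ Cartier, and put $\Omega=\omega_Z^\bullet[-n]$. The natural map $\omega_Z=\mathcal H^0(\Omega)\to\Omega$ is nonzero on the derived fibre at every closed point.*

*Proof.* Work over the local ring $(R,\mathfrak m)$ of the point, and identify $H^0(\Omega)$ with $R$.

Let $i\ge1$ and $\mathfrak p\in\operatorname{Supp}H^i(\Omega)$. Local duality gives $\operatorname{depth}R_{\mathfrak p}\le\operatorname{ht}\mathfrak p-i$. Serre's condition $S_2$ then forces $\operatorname{ht}\mathfrak p\ge i+2$.

There is an $R$-module $M$ with $M\ne\mathfrak mM$ on which every system of parameters is a regular sequence [BH, §§8.4–8.5]. For $i\ge1$, the annihilator of a nonzero $H^i(\Omega)$ contains $i+2$ elements of a system of parameters. So $\operatorname{Ext}^{i+1}_R(H^i(\Omega),M)=0$.

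It follows that $\operatorname{Hom}(\tau_{\ge1}\Omega,M[1])=0$, and every map $R\to M$ extends to $\Omega$. Since $M\ne\mathfrak mM$, the residue map $R\to\mathbb C$ factors through $M$, and hence through $\Omega$. This proves the lemma. ∎

The following lemma does not use ampleness, so it also holds with $X$ and $Y$ exchanged.

**Lemma 3.3.** *Suppose $K_X$ is Cartier. Let $\nu:C\to X$ be a morphism from a smooth projective curve, with $\nu(C)\times\{y\}\subset W$ for a closed point $y\in Y$. Then $\deg\nu^*\omega_X\le0$.*

*Proof.* For a bounded above coherent complex $F$ on $C$, let $r_{i,\mu}$ be the rank of the Harder–Narasimhan factor of slope $\mu$ of the bundle $\mathcal H^{-i}(F)/\text{torsion}$. Put
$$h(F)=\sum r_{i,\mu}z^\mu t^i\in\mathbb Z[z^{\mathbb Q}]((t)).$$
This ring is a domain. The invariant $h$ is multiplicative, by the Künneth formula and because tensor products of semistable bundles are semistable in characteristic zero.

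Pull (2.1) back along $(\nu,y)$. The pullback of $\mathcal K$ is nonzero at the generic point of $C$, so its invariant can be cancelled. We get
$$h(L\nu^*\omega_X^\bullet)=P(\omega_Y^\bullet,y)\in\mathbb Z((t)).$$
Thus every cohomology sheaf of $L\nu^*\omega_X^\bullet$ is, modulo torsion, zero or semistable of slope zero.

Put $\Omega=\omega_X^\bullet[-\dim X]$. The map $\nu^*\omega_X\to\mathcal H^0(L\nu^*\Omega)/\text{torsion}$ is nonzero. Otherwise $\nu^*\omega_X\to L\nu^*\Omega$ would vanish on a nonempty affine open subset, contradicting Lemma 3.2. Semistability now gives $\deg\nu^*\omega_X\le0$. ∎

If $K_X$ is Cartier and $\epsilon=1$, Lemma 3.3 shows that $v$ contracts no curve, so Lemma 3.1(i) applies.

If $K_X$ is Cartier and $\epsilon=-1$, then $K_Y$ is Cartier by Theorem A(2). Lemma 3.3 for $Y$ gives $v^*K_Y\cdot C\le0$ for every curve $C$ contracted by $u$, so Lemma 3.1(ii) applies.

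This completes the proof of Theorem A. ∎

## 4. Complexes of finite homological dimension with prescribed class

The following proposition is the source of the counterexample. It is in the spirit of the modules of Dutta, Hochster and McLaughlin [DHM] and their K-theoretic construction by Roberts and Srinivas [RS].

**Proposition 4.1.** *Let $A$ be a finitely generated ℂ-domain whose singular locus is a single maximal ideal $\mathfrak m$, and let $N$ be a finitely generated $A$-module. There is $s\ge1$ with the following property. For every nonzero $h\in\mathfrak m^s$, with $B=A/(h)$, there is $Q\in D^b(B)$ that is perfect over $A$ and satisfies*
$$[Q]=[N\otimes^L_AB]\quad\text{in }K_0(D^b(B)).$$

*Proof.* For a quotient ring $R$ of $A$, let $\mathcal Q(R)$ be the Verdier quotient of the homotopy category of bounded complexes of finite $R$-modules by the complexes that are perfect over $A$. Acyclic complexes are perfect, so $\mathcal Q(R)$ is also a quotient of $D^b(R)$. Define $\mathcal Q_{\mathfrak m}$ in the same way, using finite $A$-modules supported at $\mathfrak m$. A hat denotes idempotent completion, which is again triangulated [BS].

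The category $\mathcal Q(A)$ is the singularity category of $A$. By [Or, Lemmas 2.1 and 2.6, Proposition 2.7], the functor $\mathcal Q_{\mathfrak m}\to\mathcal Q(A)$ is fully faithful, and every object of $\mathcal Q(A)$ is a direct summand of an object in its image. So $N$ is the image of an idempotent endomorphism $e$ of some $G\in\mathcal Q_{\mathfrak m}$.

The object $G$, a roof representing $e$, and a diagram witnessing $e^2=e$ involve only finitely many modules of finite length. Choose $s$ such that $\mathfrak m^s$ annihilates all of them. Then $(G,e)$ is defined in $\mathcal Q(A/\mathfrak m^s)$.

Let $0\ne h\in\mathfrak m^s$. Restriction of scalars $i_*$ and the functor $i^*=-\otimes_A^LB$ induce functors between $\mathcal Q(B)$ and $\mathcal Q(A)$, because $B$ is perfect over $A$. The pair $(G,e)$ defines an object $\widetilde N\in\widehat{\mathcal Q}(B)$ with $i_*\widetilde N\cong N$.

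The complex of $B$-bimodules $B\otimes^L_AB$ has cohomology $B$ in degrees $-1$ and $0$, and no other cohomology. Its truncation triangle gives a distinguished triangle
$$F[1]\to i^*i_*F\to F\to F[2]$$
that is functorial in $F\in D^b(B)$. Being functorial, it descends to $\mathcal Q(B)$ and passes to images of idempotents.

Taking $F=\widetilde N$ gives
$$[i^*N]=[\widetilde N[1]]+[\widetilde N]=0\quad\text{in }K_0(\widehat{\mathcal Q}(B)).$$
The map $K_0(\mathcal Q(B))\to K_0(\widehat{\mathcal Q}(B))$ is injective [Th, Corollary 2.3]. So $[i^*N]=0$ in $K_0(\mathcal Q(B))$.

Let $\mathcal P\subset D^b(B)$ be the thick subcategory of complexes perfect over $A$. Then $K_0(\mathcal Q(B))$ is the cokernel of $K_0(\mathcal P)\to K_0(D^b(B))$. Every element of $K_0(\mathcal P)$ is the class of an object, which gives $Q$. ∎

## 5. Proof of Theorem B

### Step 1. The standard flop

Let
$$S_0=\{[t:z]\in\mathbb P(\mathbb C\oplus(\mathbb C^3\otimes\mathbb C^3)):\operatorname{rank}z\le1\}$$
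be the projective cone over $\mathbb P^2\times\mathbb P^2$, with hyperplane class $H$. It is a Gorenstein fivefold with $K_{S_0}=-4H$. Its only singular point is the vertex $o=[1:0]$. It has two small resolutions inside $\mathbb P^2\times S_0$:
$$X_0=\{([x],[t:z]):z\in x\otimes\mathbb C^3\},\qquad Y_0=\{([y],[t:z]):z\in\mathbb C^3\otimes y\}.$$
In each, the fibre over $o$ is $\mathbb P^2$. The preimage of the chart $\operatorname{Spec}A=\{t\ne0\}$ is the total space of $\mathcal O_{\mathbb P^2}(-1)^{\oplus3}$.

Let $D$ on $X_0$ and $D'$ on $Y_0$ be the pullbacks of the class of a line in $\mathbb P^2$. On $S_0\setminus\{o\}$ we have $D+D'\sim H$. We use the same letters for pullbacks of these classes, and for their extensions across subsets of codimension at least two. The symbol $\equiv$ means linear equivalence modulo $\mathbb ZH$.

Call a coherent sheaf on a finite $S_0$-scheme **good** if its direct image on $S_0$ locally has projective dimension at most one. Direct sums of good sheaves, and their twists by multiples of $H$, are good. By the Auslander–Buchsbaum formula, a good sheaf on a four-dimensional finite $S_0$-scheme is maximal Cohen–Macaulay.

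Steps 2–4 prove the following statement.

**Proposition 5.1.** *There is a normal projective fourfold $S$, finite over $S_0$ and with $o$ in its image, such that $\mathcal O_S$ is good and $K_S\sim_{\mathbb Q}aD+bH$ with $a,b>0$.*

### Step 2. A good sheaf with determinant $-D$

Apply Proposition 4.1 to $A$ and the reflexive module $N$ of class $D$, obtaining an integer $s$. Let $S_1\subset S_0$ be cut out by a general section of $\mathfrak m_o^s\,\mathcal O((s+1)H)$.

By Bertini's theorem, $S_1\setminus\{o\}$ is smooth and $S_1\cap\{t=0\}$ is integral. So $S_1$ is a normal Gorenstein fourfold with $K_{S_1}\equiv0$, and $\mathcal O_{S_1}$ is good. Its affine chart is $\operatorname{Spec}B$, with $B=A/(h)$ and $h\in\mathfrak m^s$. The kernel of $\operatorname{Cl}S_1\to\operatorname{Cl}B$ is $\mathbb ZH$.

Taking determinants on the smooth locus defines an additive first Chern class with values in the class group. The complex $Q$ of Proposition 4.1 has $c_1(Q)=D$. A high syzygy in a free $B$-resolution of $Q$ is then a $B$-module of finite projective dimension over $A$, with $c_1=\pm D$.

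Extend this module to a coherent sheaf on $S_1$. Take its fourth or fifth syzygy in a resolution by sums of sheaves $\mathcal O(jH)$, choosing the parity to fix the sign. The result is a maximal Cohen–Macaulay sheaf $\mathcal M$ on $S_1$ with

$$c_1(\mathcal M)\equiv-D. \tag{5.1}$$

It is locally free away from $o$. It has finite projective dimension over $\mathcal O_{S_0}$: at $o$ by construction, and elsewhere because $S_0$ is smooth there. By Auslander–Buchsbaum, $\mathcal M$ is good. Adding free summands, we may assume its rank $\rho$ is at least two.

### Step 3. Splitting into sheaves of rank one

We use the classical spectral and cameral covers of an endomorphism.

**Lemma 5.2.** *There is a finite flat morphism $\tau:T\to S_1$ from a normal variety, with $K_T\equiv0$ and $\mathcal O_T$ good, and there are Weil divisors $P_1,\dots,P_\rho$ on $T$ such that each $\mathcal O_T(P_i)$ is good and $\sum_iP_i\equiv-D$.*

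*Proof.* Choose $\ell>0$ such that $\mathcal End(\mathcal M)(\ell H)$ is globally generated, and let $\alpha$ be a general section. The coefficients of its characteristic polynomial $\chi(\lambda)$ are sections of the sheaves $\mathcal O(j\ell H)$; they extend over $o$ by normality.

Define $T$ in the total space of $\mathcal O(\ell H)^{\oplus\rho}$ by the $\rho$ equations expressing
$$\chi(\lambda)=\prod_{i=1}^\rho(\lambda-\lambda_i).$$
This splitting algebra is locally free, with basis the monomials $\prod\lambda_i^{e_i}$ for $0\le e_i\le\rho-i$. So $\tau_*\mathcal O_T$ is the direct sum of $\mathcal O_{S_1}$ and negative powers of $\mathcal O(H)$. Hence $\mathcal O_T$ is good, and $T$ is connected and Cohen–Macaulay. By adjunction, $\omega_T$ is a power of $\mathcal O(H)$.

*Normality.* A matrix is *regular* if it has a cyclic vector. The non-regular matrices have codimension three in $\mathfrak{gl}_\rho$, and the characteristic polynomial map $\mathfrak{gl}_\rho\to\mathbb A^\rho$ is smooth at regular matrices.

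By global generation, the evaluation map $(\alpha,x)\mapsto\alpha(x)\in\mathfrak{gl}_\rho$ is smooth in local trivialisations over $S_1\setminus\{o\}$. So, for general $\alpha$, the open set $S_1'\subset S_1\setminus\{o\}$ on which $\alpha$ is regular has complement of codimension at least three. Also, the eigenvalues of $\alpha$ are generically distinct.

As $\alpha$ varies, the total space of the covers $\tau^{-1}(S_1')$ is locally smooth over the affine space of ordered roots, so it is smooth. By generic smoothness, $\tau^{-1}(S_1')$ is smooth for general $\alpha$. Serre's criterion shows that $T$ is normal.

*The divisors.* Let $\Sigma$ be the subscheme $\{\chi(\lambda)=0\}$ of the total space of $\mathcal O(\ell H)$. Since $\mathcal M$ is torsion-free, the Cayley–Hamilton theorem makes it an $\mathcal O_\Sigma$-module, with $\lambda$ acting as $\alpha$.

Each root $\lambda_i$ defines a map $\tau_i:T\to\Sigma$. Locally over $S_1$, this map makes $\mathcal O_T$ a free $\mathcal O_\Sigma$-module of rank $(\rho-1)!$. Put $\mathcal P_i=\tau_i^*\mathcal M$. Then $\tau_*\mathcal P_i$ is locally a direct sum of copies of $\mathcal M$. So $\mathcal P_i$ is good, hence maximal Cohen–Macaulay, hence reflexive.

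Over $S_1'$, the sheaf $\mathcal M$ is locally isomorphic to $\mathcal O[\lambda]/(\chi)$. Thus $\mathcal P_i$ has rank one, and we write $\mathcal P_i=\mathcal O_T(P_i)$. Over the same open set, the natural map $\tau^*\mathcal M\to\bigoplus_i\mathcal P_i$ is locally the evaluation map
$$\mathcal O_T[\lambda]/(\chi)\longrightarrow\bigoplus_i\mathcal O_T[\lambda]/(\lambda-\lambda_i).$$
Its determinant is the Vandermonde product $\prod_{i<j}(\lambda_j-\lambda_i)$, a nonzero global section of $\mathcal O_T\bigl(\binom\rho2\ell H\bigr)$. Therefore $\sum_iP_i\equiv\tau^*c_1(\mathcal M)\equiv-D$ by (5.1). ∎

### Step 4. A cyclic cover

We construct a cyclic cover of $T$ whose eigensheaves are twists of $\mathcal O_T$ and of the $\mathcal O_T(P_i)$, with every $P_i$ occurring equally often.

Choose distinct integers $n_1,\dots,n_\rho\ge2$ on which Euler's function $\varphi$ takes the same value $w$. Their existence is classical. Indeed, the integers with at least $k$ distinct odd prime factors have density one, and their totients are divisible by $2^k$. So $(1-o(1))x$ integers up to $x$ share at most $x/2^k$ totient values, and it suffices to take $2^k>\rho$.

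Let $m$ be a common multiple of the $n_i$. For $e\mid m$, put $\gamma_e=P_i$ if $e=m/n_i$, and $\gamma_e=0$ otherwise. In particular $\gamma_m=0$. By Möbius inversion, there are integral Weil divisors $\beta_d$, for $d\mid m$, with
$$\sum_{d\mid e}\beta_d=\gamma_e\quad\text{for all }e\mid m.$$
Exactly $\varphi(n_i)=w$ integers $j\in[0,m)$ satisfy $\gcd(j,m)=m/n_i$. Hence

$$\sum_{d\mid m}\beta_d=0,\qquad \sum_{d\mid m}\frac md\beta_d=\sum_{j=0}^{m-1}\gamma_{\gcd(j,m)}=w\sum_iP_i\equiv-wD. \tag{5.2}$$

For $c\gg0$, choose two general members $\Theta_d,\Theta_d'$ of $|\beta_d+cH|$ for each $d\mid m$. By Bertini's theorem on the smooth locus of $T$, these divisors are nonzero and reduced, and no two share a component. Put
$$\Delta=\sum_{d\mid m}\frac1d(\Theta_d-\Theta_d').$$
Then $m\Delta=\operatorname{div}(\psi)$ for a rational function $\psi$.

Let $\pi:S\to T$ be the normalisation of $T$ in $\mathbb C(T)(\psi^{1/m})$. This extension has degree $m$, because $\psi$ has order one along $\Theta_m$. For $g\in\mathbb C(T)^\times$, the element $g\psi^{j/m}$ is integral over an open subset of $T$ exactly when $\operatorname{div}(g)+j\Delta\ge0$ there. Hence
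$$\pi_*\mathcal O_S=\bigoplus_{j=0}^{m-1}\mathcal O_T(\lfloor j\Delta\rfloor).$$
By the first identity in (5.2),
$$\lfloor j\Delta\rfloor=\sum_{d\mid m}\bigl(\lfloor j/d\rfloor\Theta_d-\lceil j/d\rceil\Theta_d'\bigr)\equiv-\sum_{d\mid m,\ d\nmid j}\beta_d=\gamma_{\gcd(j,m)}.$$
So every summand is a twist of $\mathcal O_T$ or of some $\mathcal O_T(P_i)$ by a multiple of $H$. Thus $\mathcal O_S$ is good.

The cover has ramification index $d$ along $\Theta_d$ and $\Theta_d'$, and is unramified along all other divisors. The Hurwitz formula and (5.2) give
$$K_S\sim_{\mathbb Q}\pi^*\Bigl(K_T+2\sum_{d\mid m}\bigl(1-\tfrac1d\bigr)(\beta_d+cH)\Bigr)\sim_{\mathbb Q}\frac{2w}{m}D+bH,$$
where $b\to\infty$ as $c\to\infty$. This proves Proposition 5.1, with $a=2w/m$. ∎

### Step 5. The flip

Put
$$X=X_0\times_{S_0}S,\qquad Y=Y_0\times_{S_0}S,$$
with projections $f:X\to S$ and $g:Y\to S$. Let $S^\circ\subset S$ be the preimage of $S_0\setminus\{o\}$.

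Over any affine open subset of $S_0$, there is a resolution

$$0\to F_1\to F_0\to\mathcal O_S\to0 \tag{5.3}$$

by finite projective modules. The pullback of $F_1\to F_0$ to the integral scheme $X_0$ is generically injective, hence injective. So (5.3) pulls back to a resolution of $\mathcal O_X$ over the smooth fivefold $X_0$. Therefore $X$ is Cohen–Macaulay of pure dimension four.

The map $f$ is an isomorphism over $S^\circ$, and $X\setminus f^{-1}(S^\circ)$ has dimension exactly two. By Serre's criterion, $X$ is a normal variety, and $f$ is small. The same holds for $Y$ and $g$.

Canonical divisors can thus be computed on $S^\circ$:
$$K_X\sim_{\mathbb Q}aD+bH,\qquad K_Y\sim_{\mathbb Q}-aD'+(a+b)H.$$
Both are ℚ-Cartier. The maps from $X$ and $Y$ to $\mathbb P^2\times S_0$ are finite. Hence $K_X$ is ample and $-K_Y$ is $g$-ample. Since $g$ contracts curves, $K_Y$ is not nef.

### Step 6. The derived equivalence

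We adapt the usual tilting proof of the derived equivalence for the standard flop. Put
$$\mathcal E=\bigoplus_{i=0}^2\mathcal O_X(iD),\qquad \mathcal E'=\bigoplus_{i=0}^2\mathcal O_Y(i(H-D')).$$
We claim that these are tilting bundles locally over $S$. That is, over the members of an affine cover of $S$, they generate the derived category and have no higher self-extensions. Over $S^\circ$ this is clear.

Now work over the preimage of $\operatorname{Spec}A$. There $X$ is affine over $\mathbb P^2$. Since $\mathcal O\oplus\mathcal O(1)\oplus\mathcal O(2)$ generates $D_{qc}(\mathbb P^2)$, its pullback $\mathcal E$ is a generator.

On the total space of $\mathcal O_{\mathbb P^2}(-1)^{\oplus3}$, for $i>0$ and $j\ge-2$,
$$H^i(\mathcal O(jD))=\bigoplus_{k\ge0}H^i\bigl(\mathbb P^2,\mathcal O(j)\otimes\operatorname{Sym}^k(\mathcal O(1)^{\oplus3})\bigr)=0 .$$
The pullback of (5.3) gives the same vanishing on the corresponding open subset of $X$. Hence $R^if_*\mathcal End(\mathcal E)=0$ for $i>0$. The same argument applies to $\mathcal E'$, which proves the claim.

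The bundles $\mathcal E$ and $\mathcal E'$ agree on $S^\circ$, whose complement has codimension two in each of the normal varieties $X$ and $Y$. So
$$\Lambda:=f_*\mathcal End(\mathcal E)\cong g_*\mathcal End(\mathcal E')$$
as coherent $\mathcal O_S$-algebras.

Consider the functor $Rf_*\mathcal Hom(\mathcal E,-)$ and its left adjoint $f^{-1}(-)\otimes^L_{f^{-1}\Lambda}\mathcal E$. For a tilting bundle on a scheme projective over an affine variety, these are inverse equivalences of bounded above coherent derived categories, and they preserve boundedness [TU, Lemma 3.3]. No smoothness is required. Invertibility of the unit and counit, and boundedness, can be checked locally on $S$. Therefore
$$D^b(X)\simeq D^b(\operatorname{coh}\Lambda)\simeq D^b(Y).$$

The tilting property and the isomorphism of algebras survive flat base change. So for every flat projective morphism $Z\to S$,

$$D^b(Z\times_SX)\simeq D^b(Z\times_SY). \tag{5.4}$$

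Let $C$ be a smooth projective curve of genus two. Taking $Z=S\times C^{n-4}$ proves Theorem B(1).

### Step 7. The anti-ample case

For an integer $e>0$, let
$$Z=\mathbf{Proj}_S\Bigl(\bigoplus_{j\ge0}\mathcal O_S(jeH)\otimes H^0(C,3jK_C)\Bigr)[t],\qquad\deg t=1 .$$
This is a Zariski locally trivial bundle over $S$. Its fibre is the projective cone over the tricanonical embedding of $C$, which is a normal surface. So $Z_X=Z\times_SX$ and $Z_Y=Z\times_SY$ are normal Cohen–Macaulay projective sixfolds. They are derived equivalent by (5.4).

The tautological class $\xi$ is globally generated, relatively very ample, and trivial on the section of vertices. That section has codimension two. Its complement in $Z_Y$ is the total space of $\mathcal O(eH+3K_C)$ over $Y\times C$. There we have $\xi\sim eH+3K_C$ and $K_{Z_Y}\sim K_Y+K_C-\xi$. Hence
$$-K_{Z_Y}\sim_{\mathbb Q}\Bigl(\frac e3H-K_Y\Bigr)+\frac23\xi,$$
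and the same formula holds with $X$ in place of $Y$. In particular both sixfolds are ℚ-Gorenstein.

For $e>3(a+b)$, the class $\frac e3H-K_Y$ is ample on $Y$. So $-K_{Z_Y}$ is ample.

On the other hand, take a curve in $X$ contracted by $f$, and lift it to the section of vertices of $Z_X$. Both $H$ and $\xi$ have degree zero on it, while $K_X$ has positive degree. So $-K_{Z_X}$ is not nef.

Replacing $Z$ by $Z\times\mathbb P^{n-6}$ proves Theorem B(2). ∎

## References

[Ba1] M. Ballard, *Equivalences of derived categories of sheaves on quasi-projective schemes*, arXiv:0905.3148.

[Ba2] M. Ballard, *Derived categories of sheaves on singular schemes with an application to reconstruction*, Adv. Math. 227 (2011).

[BH] W. Bruns, J. Herzog, *Cohen–Macaulay rings*, Cambridge University Press, 1993.

[BO] A. Bondal, D. Orlov, *Reconstruction of a variety from the derived category and groups of autoequivalences*, Compositio Math. 125 (2001).

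[BS] P. Balmer, M. Schlichting, *Idempotent completion of triangulated categories*, J. Algebra 236 (2001).

[DHM] S. Dutta, M. Hochster, J. McLaughlin, *Modules of finite projective dimension with negative intersection multiplicities*, Invent. Math. 79 (1985).

[Fu] W. Fulton, *Intersection theory*, 2nd ed., Springer, 1998.

[GL] E. Guisado Villalgordo, P. Lank, *Remarks on Fourier–Mukai invariances*, arXiv:2611.21703.

[HLS] D. Hernández Ruipérez, A. C. López Martín, F. Sancho de Salas, *Relative integral functors for singular fibrations and singular partners*, J. Eur. Math. Soc. 11 (2009).

[Ho] M. Hochster, *Canonical elements in local cohomology modules and the direct summand conjecture*, J. Algebra 84 (1983).

[Hu] D. Huybrechts, *Fourier–Mukai transforms in algebraic geometry*, Oxford University Press, 2006.

[IO] D. Ito, N. Olander, *Bondal–Orlov reconstruction for tame stacks with trivial generic stabilizer*, arXiv:2609.28867.

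[Ka1] Y. Kawamata, *D-equivalence and K-equivalence*, J. Differential Geom. 61 (2002).

[Ka2] Y. Kawamata, *Francia's flip and derived categories*, in *Algebraic Geometry*, de Gruyter, 2002.

[KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge University Press, 1998.

[La] P. Lank, *Krull dimension is a Fourier–Mukai invariant*, arXiv:2611.41136.

[LO] V. Lunts, D. Orlov, *Uniqueness of enhancement for triangulated categories*, J. Amer. Math. Soc. 23 (2010).

[Or] D. Orlov, *Formal completions and idempotent completions of triangulated categories of singularities*, Adv. Math. 226 (2011).

[RS] P. Roberts, V. Srinivas, *Modules of finite length and finite projective dimension*, Invent. Math. 151 (2003).

[Sp] D. Spence, *Reconstruction of projective curves from the derived category*, arXiv:2002.07961.

[Th] R. Thomason, *The classification of triangulated subcategories*, Compositio Math. 105 (1997).

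[TU] Y. Toda, H. Uehara, *Tilting generators via ample line bundles*, Adv. Math. 223 (2010).
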